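\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{discussion}[theorem]{Discussion}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\ord}{ord}
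\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\Spec}{Spec}

\title[A contact criterion for unramified torsion]{A contact criterion for unramified torsion \\ in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Coleman's theorem on the ramification of torsion points from curves in their Jacobians to subvarieties of any dimension. Over an absolutely unramified base, a ramified torsion or division point of a commutative group scheme can lie on a subscheme only if the special fiber of that subscheme has contact of order at least $p-1$ with a one-parameter subgroup. When the contact is smaller, we bound from below the $p$-adic distance from the point to the subscheme. Both statements are sharp. For subvarieties of abelian varieties we deduce explicit ranges of primes at which all division points are unramified. The proof uses an operator that can be viewed as differentiating the equations of the point in the direction of $p$.
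\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $X$ be a curve of genus $g\geq 2$ over a number field, embedded in its Jacobian. Coleman \cite{Col} proved that the torsion points on $X$ are unramified at every absolutely unramified prime of good reduction with residue characteristic $p>2g$. This theorem is one half of Buium's explicit form of the Manin--Mumford conjecture \cite{Bui}; the other half is a count of the unramified points. Coleman conjectured that $p\geq5$ is enough. After work of Tamagawa \cite{Tam} and Hoshi \cite{Hos}, the conjecture was recently proved by Minamide \cite{Min}. Dogra and Pandit have extended Coleman's theorem to division points \cite{DP} and to unlikely intersections on curves \cite{DP2}.

In higher dimension, it is the unramified half of this program that has been developed. Miller and Morrow \cite{MM} bound the number of unramified torsion points on subvarieties with ample cotangent bundle, and Dogra and Saha \cite{DS} treat an unramified version of the Zilber--Pink conjecture. The ramification arguments for curves depend on Newton polygons in one variable or on linear systems on the curve, and we know of no counterpart for subvarieties of larger dimension in an abelian variety. Raynaud's finiteness theorem \cite{Ray2} shows that the isolated torsion points of a fixed subvariety are unramified at almost all primes, but it does not say at which.

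In this paper we prove Coleman's theorem in every dimension. Throughout, $p$ is an odd prime, $k$ is an algebraically closed field of characteristic $p$, $W=W(k)$, and $K=W[1/p]$. We normalize the valuation $v$ on $\ol K$ by $v(p)=1$. Let $G$ be a smooth separated commutative group scheme of finite type and positive relative dimension over $W$. A \emph{division point} is a point $Q\in G(\cO_{\ol K})$ such that $nQ\in G(W)$ for some $n\geq1$. Torsion points are examples. We call $Q$ \emph{unramified} if $Q\in G(W)$, and \emph{ramified} otherwise.

For a closed subscheme $X\subseteq G$, let $v(Q,X)$ be the least valuation at $Q$ of a local equation of $X$, so that $v(Q,X)=\infty$ exactly when $Q$ lies on $X$. For $x\in X(k)$, the \emph{contact order} $c(X_k,x)$ is the largest $s\leq p$ such that $X_k$ contains a jet $x+\exp(t\xi)$ modulo $t^s$, with $0\neq\xi\in\Lie G_k$; see Definition~\ref{def:contact}.

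\begin{theorema}[Theorem~\ref{thm-A}]
Let $X\subseteq G$ be a closed subscheme, and let $Q$ be a ramified division point whose reduction $x$ lies on $X_k$. If $c=c(X_k,x)\leq p-2$, then
\[ v(Q,X)\leq\frac{c}{p-1}. \]
In particular, $Q$ does not lie on $X$.
\end{theorema}

No smoothness of $X$ is assumed, and the dimensions of $X$ and $G$ play no role. Neither the hypothesis on $c$ nor the bound can be improved (Example~\ref{ex:sharp}). The inequality is an explicit form, for ramified points, of the conjecture of Tate and Voloch \cite{TV} that torsion points off a subvariety stay away from it $p$-adically. Scanlon \cite{Sca} proved the qualitative statement for semiabelian varieties over $\ol{\mathbb Q}_p$.

A multiplicity estimate bounds the contact order in terms of the degree, which leads to a statement for arbitrary subvarieties.

\begin{theoremb}[Theorem~\ref{thm-B}]
Let $\cA$ be an abelian scheme of relative dimension $g$ over $W$, and let $X\subseteq\cA$ be a closed subscheme. Suppose that $X_k$ has dimension $n$ and is cut out by sections of an ample, globally generated line bundle $\cL$ on $\cA_k$. If
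\[ p\geq (n+1)\,2^g\,(\cL^g)+2, \]
then every ramified division point on $X$ reduces into a translate of a nonzero abelian subvariety that is contained in $X_k$.
\end{theoremb}

Thus, if $X_k$ contains no such translate, for instance if it is smooth with ample cotangent bundle, then all division points on $X$ are unramified. In that case any bound for the unramified torsion points, such as that of \cite{MM} where it applies, is a bound for all of them. As in Coleman's theorem, the hypothesis concerns the reduction of $X$. We prove nothing about primes at which $X$ acquires a translate, and we do not claim that the constant in Theorem~B is optimal. For general complete intersections the degree drops out, and the two ranges of primes familiar from curves reappear.

\begin{theoremc}[Theorem~\ref{thm-C}]
Let $\cA$ be an abelian scheme of relative dimension $g$ over $W$, and let $X\subseteq \cA$ be a closed subscheme. Suppose that $X_k$ is the intersection of $r\geq1$ general hypersurfaces of degrees at least $2g-1$ in a projective embedding of $\cA_k$. If $p>2g$, or if $r\geq g/2$ and $p\geq5$, then every division point on $X$ is unramified.
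\end{theoremc}

One step of our proof resembles the idea behind the Jacobian criterion of Hochster and Jeffries \cite{HJ}: treat $p$ as one more variable, and use a $p$-derivation to differentiate equations with respect to it. For the Eisenstein equation of a ramified point, the resulting column is the only one of the mixed Jacobian matrix that survives at the closed point. It gives a formula for the operator $y\mapsto-y^p/p$ that we use to differentiate relations $y^p=0$, which ordinary derivations do not see. We show that suitable powers of the coordinates of a division point lie in a vector space spanned by the $p$th powers and the derivatives of its own elements. This property passes to products, and it prevents cancellation between homogeneous components of different degrees in an equation of $X$.

Several tools are classical. The module in Section~\ref{sec:log} is a truncation of Fontaine's Witt covectors, and the pair $(M,L)$ there is a finite Honda system \cite{Hon,Fon}. The operators $\partial_i$ of Section~\ref{sec:pder} are forms of the divided Frobenius maps of Fontaine and Laffaille \cite{FL}, and Lemma~\ref{lem:gap} is a relative of Raynaud's bound on tame inertia weights \cite{Ray1}. Proposition~\ref{prop:zero} follows Philippon's method for zero estimates \cite{Phi}. The use of $p$-derivations to study torsion points goes back to Buium \cite{Bui}. Apart from standard facts, the only result we quote is the theorem of Honda recalled in Discussion~\ref{disc:honda}.

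\section{$p$-derivations and ramified valuation rings}\label{sec:pder}

\subsection{The derivative in the direction of $p$}

\begin{notation}
Let $\sigma$ be the Frobenius of $W$, and let $R=W[[T]]$. Let $\Phi$ be the $\sigma$-linear continuous ring endomorphism of $R$ with $\Phi(T)=T^p$. The associated $p$-derivation is $\delta(a)=(\Phi(a)-a^p)/p$. With $C_p(a,b)=(a^p+b^p-(a+b)^p)/p\in ab\,\mathbb{Z}[a,b]$, the following hold modulo $p$; cf.\ \cite[\S2]{HJ}:
\begin{equation}\label{eq:delta}
\begin{aligned}
\delta(a+b)&\equiv\delta(a)+\delta(b)+C_p(a,b), & \delta(a^p)&\equiv0,\\
\delta(ab)&\equiv a^p\delta(b)+b^p\delta(a), & \delta(pa)&\equiv a^p.
\end{aligned}
\end{equation}
Also, $\delta(T^sR)\subseteq T^{ps}R$. A bar denotes reduction modulo $p$, and $\ord$ denotes the order in $T$, with $\ord 0=\infty$.
\end{notation}

\begin{notation}\label{not:E}
In this section and the next, $E/K$ is a finite extension of degree $N\geq2$, with valuation ring $O$ and uniformizer $\pi$. It is totally ramified, so $O=R/(m)$ for an Eisenstein polynomial $m=T^N+ph$, with $T\mapsto\pi$. Hence
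\[ \ol O=O/pO=k[T]/(T^N), \]
and $v(a)=\ord(\ol a)/N$ for $a\in O\smallsetminus pO$. For $i\geq 0$ we set
\[ \Fil^i=\{y\in\ol O \mid \ord y\geq iN/p\}. \]
\end{notation}

The mixed Jacobian matrix of $m$ in the sense of \cite{HJ} is $[\,\delta(m)\ \ (dm/dT)^p\,]$. Its second entry vanishes at the closed point because $N\geq 2$. By \eqref{eq:delta}, its first entry is $\delta(m)\equiv h^p$ modulo $p$, a unit, as the regularity of $O$ requires. We think of $\ol h$ as $\partial m/\partial p$.

\begin{definition}
For $y\in\Fil^1$, choose a lift $a\in O$. Then $a^p\in pO$, and we let $\partial y\in\ol O$ be the class of $-a^p/p$.
\end{definition}

This does not depend on the lift, since $(a+pb)^p\equiv a^p$ modulo $p^2$. One has $\partial(y+z)=\partial y+\partial z+C_p(y,z)$ and $\partial(by)=b^p\partial y$ for $y,z\in\Fil^1$ and $b\in\ol O$. These are the rules for a perivation in \cite{HJ}, with the term involving $y^p=0$ omitted. The operator $\partial$ is computed by the first column of the mixed Jacobian matrix.

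\begin{lemma}\label{lem:chain}
If $u\in R$ lifts $y\in\Fil^1$, then $\partial y$ is the class of $\ol h\,\ol u^{\,p}/T^N\in k[[T]]$.
\end{lemma}

\begin{proof}
Write $u^p+pz=mq$ with $z,q\in R$. Then $z$ lifts $\partial y$, and $\ol q=\ol u^{\,p}/T^N$. Applying $\delta$ and using \eqref{eq:delta}, we get
\[ z^p\equiv q^p\delta(m)+m^p\delta(q)\equiv (qh)^p+T^{pN}\delta(q) \pmod p. \]
Thus $T^{pN}$ divides $(\ol z-\ol q\ol h)^p$ in $k[[T]]$, and so $T^N$ divides $\ol z-\ol q\ol h$.
\end{proof}

\begin{construction}\label{con:higher}
For $0\leq i\leq p-1$, define $\partial_i:\Fil^i\to\ol O$ by
\[ \partial_iy=\ol h^{\,i}\,\tilde y^{\,p}/T^{iN} \bmod T^N, \]
where $\tilde y\in k[[T]]$ lifts $y$. A change of lift alters the expression by a multiple of $T^{(p-i)N}$, so $\partial_i$ is well defined. It is additive and $p$-linear over $k$, and it kills $\Fil^{i+1}$. We have $\partial_0y=y^p$, and $\partial_1=\partial$ by Lemma~\ref{lem:chain}. If $y\in\Fil^i$ and $z\in\Fil^j$ with $i+j\leq p-1$, then
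\begin{equation}\label{eq:product}
\partial_{i+j}(yz)=\partial_i(y)\,\partial_j(z).
\end{equation}
\end{construction}

\subsection{Weights}

\begin{definition}
Let $0\leq j\leq p-1$. A $k$-subspace $\cN\subseteq\ol O$ has \emph{weight at most $j$} if
\[ \cN\subseteq\sum_{i=0}^j\partial_i(\cN\cap\Fil^i). \]
\end{definition}

For a subspace $\cM$, we write $\cM^j$ for the span of the products of $j$ elements of $\cM$.

\begin{lemma}\label{lem:products}
If $\cM$ has weight at most $1$ and $1\leq j\leq p-1$, then $\cM^j$ has weight at most $j$.
\end{lemma}

\begin{proof}
A product of $j$ elements of $\cM$ is a sum of terms $\partial_{i_1}(y_1)\cdots\partial_{i_j}(y_j)$ with $i_a\in\{0,1\}$ and $y_a\in\cM\cap\Fil^{i_a}$. By \eqref{eq:product}, such a term equals $\partial_i(y_1\cdots y_j)$, where $i=\sum i_a\leq j$. Moreover $y_1\cdots y_j\in\cM^j\cap\Fil^i$.
\end{proof}

\begin{lemma}\label{lem:gap}
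If $\cN$ has weight at most $j\leq p-1$, then every nonzero element of $\cN$ has order at most $jN/(p-1)$.
\end{lemma}

\begin{proof}
Choose a basis $y_1,\dots,y_n$ of $\cN$ with orders $s_1<\dots<s_n$. The order of any nonzero element of $\cN$ is one of the $s_a$, and each $\cN\cap\Fil^i$ is spanned by part of this basis. Let $i_a$ be the largest $i\leq j$ with $y_a\in\Fil^i$, and put $z_a=\partial_{i_a}y_a$. Since $\partial_iy_a=0$ for $i<i_a$, the space $\sum_{i\leq j}\partial_i(\cN\cap\Fil^i)$ is spanned by $z_1,\dots,z_n$. It contains the $n$-dimensional space $\cN$, so the $z_a$ form a basis of $\cN$. In particular, $z_n$ is a nonzero element of $\cN$. Therefore
\[ s_n\geq\ord z_n\geq ps_n-jN, \]
which gives $s_n\leq jN/(p-1)$.
\end{proof}

\section{Logarithms of division points}\label{sec:log}

In this section we attach a subspace of weight at most $1$ to a point whose logarithm is defined over $K$.

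\subsection{Series with integral derivative}

\begin{notation}
Let $\cP$ be the $W$-module of series $\lambda=\sum_{n\geq1}c_nT^n\in K[[T]]$ with $nc_n\in W$ for all $n$. Define operators on $\cP$ by
\[ F\lambda=\sum_n\sigma(c_n)T^{pn},\qquad V\lambda=\sum_np\,\sigma^{-1}(c_{pn})T^n. \]
Then $VF\lambda=p\lambda$, and $FV\lambda\equiv p\lambda$ modulo $pTR$. Set
\[ \nu(\lambda)=\min\{\,n\,p^{v(c_n)} \mid v(c_n)\leq0\,\}. \]
This is a positive integer, except that $\nu(\lambda)=\infty$ for $\lambda\in pTR$. Comparing coefficients shows that $\nu(F\lambda)=p\,\nu(\lambda)$, that $\nu(V\lambda)\geq\nu(\lambda)$, and that the series with $\nu\geq N$ form a $W$-submodule. We put
\[ \cD=\cP/\{\lambda \mid \nu(\lambda)\geq N\}. \]
On $\cD$ we have $FV=VF=p$. If $p^a\geq N$, then $F^a$, and hence $p^a$, kills $\cD$. We write $[p]$ and $[F]$ after a module for the kernels of $p$ and $F$.
\end{notation}

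\begin{construction}
We define two $W$-linear maps. Every $\lambda\in\cP$ converges at $T=\pi$. If $\nu(\lambda)\geq N$ and $v(c_n)=-j\leq0$, then $n\geq p^jN$, so $v(c_n\pi^n)\geq p^j-j\geq1$. Hence $\lambda(\pi)\in pO$, and evaluation at $\pi$ induces
\[ w:\cD\to E/(K+pO). \]
Next, $\lambda$ represents an element of $\cD[p]$ if and only if
\begin{equation}\label{eq:ptors}
v(c_n)=-j\leq-1\quad\Longrightarrow\quad n\geq p^{j-1}N.
\end{equation}
In that case $c_n\in W$ for $n<N$, and these coefficients are determined modulo $p$ by the class of $\lambda$. We obtain
\[ y:\cD[p]\to\ol O,\qquad y(\lambda)=\sum_{n<N}\ol c_nT^n. \]
\end{construction}

\begin{lemma}\label{lem:yw}
Let $\mu,\ell\in\cD[p]$, and assume that $w(\ell)=0$.
\begin{enumerate}
\item We have $y(F\mu)=y(\mu)^p$.
\item We have $y(V\ell)\in\Fil^1$ and $y(\ell)-\partial y(V\ell)\in k$.
\item If $V\ell=0$, then $\ell=0$.
\end{enumerate}
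\end{lemma}

\begin{proof}
Part (1) is immediate from the definitions. For (2), represent $\ell$ by $\lambda=\sum c_nT^n$, and set
\[ z=\sum_{n<N}c_nT^n,\qquad u=\sum_{N/p\leq n<N}p\,\sigma^{-1}(c_{pn})T^n. \]
By \eqref{eq:ptors}, both lie in $R$. They lift $y(\ell)$ and $y(V\ell)$ respectively, since the coefficients of $V\lambda$ in degrees $n<N/p$ lie in $pW$. In particular, $y(V\ell)\in\Fil^1$.

Consider a term $c_nT^n$ of $\lambda-z-\Phi(u)/p$. Either $n\geq N$ and $c_n\in W$, or else $v(c_n)=-j\leq-1$ and $n\geq\max(p,p^{j-1})N$. Since $p\geq3$, we have $\max(p,p^{j-1})\geq j+1$. So $c_n\pi^n\in pO$ in both cases. Furthermore $\Phi(u)/p=u^p/p+\delta(u)$, and $\delta(u)\in T^NR$. The equation $w(\ell)=0$ therefore says that
\[ z(\pi)+u(\pi)^p/p\in K+pO. \]
The left side lies in $O$, and $O\cap(K+pO)=W+pO$. Reducing modulo $p$ gives (2).

For (3), part (2) shows that $y(\ell)$ is a constant. It has no constant term, so it is zero. Thus $n\geq N$ whenever $v(c_n)=0$. Also, $\nu(V\lambda)\geq N$ says that $np^{v(c_n)}\geq N$ whenever $v(c_n)<0$. Hence $\nu(\lambda)\geq N$.
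\end{proof}

\subsection{The subspace attached to a point}

\begin{discussion}\label{disc:honda}
Let $\lambda=(\lambda_1,\dots,\lambda_g)\in K[[x_1,\dots,x_g]]^g$ be the logarithm of a commutative formal group law over $W$, written as a column and normalized so that $\lambda\equiv x$ modulo degree $2$. The $d\lambda_a$ form a basis of the invariant differentials, so the partial derivatives of the $\lambda_a$ have coefficients in $W$. We use two consequences of this. First, the coefficient of $x^\alpha$ in $\lambda_a$ has valuation at least $-\log_p|\alpha|$. Second, by Taylor's formula,
\begin{equation}\label{eq:taylor}
\lambda(\beta+p\beta')\equiv\lambda(\beta)\pmod{pTR}\qquad\text{for }\beta,\beta'\in(TR)^g.
\end{equation}
Both statements also hold for the series $\lambda^{\sigma^j}$ obtained by applying $\sigma^j$ to the coefficients.

Honda's theorem \cite[Theorem~4]{Hon} states that there are $g\times g$ matrices $C_1,C_2,\dots$ over $W$ such that
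\begin{equation}\label{eq:honda}
p\lambda(x)+\sum_{j\geq1}C_j\,\lambda^{\sigma^j}(x_1^{p^j},\dots,x_g^{p^j})\equiv0\pmod{pW[[x]]}.
\end{equation}

The terms of $\lambda$ of degree less than $p$ have coefficients in $W$. Taking this truncation of $\lambda$ as a new system of coordinates, we may arrange that $\lambda\equiv x$ modulo degree $p$. We call such coordinates \emph{exponential}.
\end{discussion}

\begin{proposition}\label{prop:weight}
Let $\lambda$ be the logarithm of a commutative formal group law over $W$ in exponential coordinates. Let $\gamma\in(TR)^g$ satisfy $\lambda(\gamma(\pi))\in K^g$. Put $i=\min_a\ord\ol\gamma_a$, assume that $i<N$, and define $b\geq0$ by
\[ ip^b<N\leq ip^{b+1}. \]
Then some subspace $\cM\subseteq\ol O$ of weight at most $1$ contains the classes of $\ol\gamma_1^{\,p^b},\dots,\ol\gamma_g^{\,p^b}$.
\end{proposition}

\begin{proof}
The series $\ell_a=\lambda_a(\gamma(T))$ lie in $\cP$. Let $L\subseteq\cD$ be the $W$-span of their classes, and let $M=\sum_{j\geq0}F^jL$. By hypothesis, $w(L)=0$. Since $F$ and $p$ are nilpotent on $\cD$, the $W$-module $M$ has finite length.

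We first check that $VM\subseteq M$. We have $\gamma_a^{p^j}\equiv\Phi^j(\gamma_a)$ modulo $pTR$. So substituting $\gamma$ into \eqref{eq:honda} and using \eqref{eq:taylor} gives $p\ell+\sum_jC_jF^j\ell\equiv0$ modulo $pTR$, where $\ell$ is the column of the $\ell_a$. Equivalently,
\[ F\Big(V\ell+\sum_{j\geq1}\sigma^{-1}(C_j)F^{j-1}\ell\Big)\equiv0\pmod{pTR}. \]
A series lies in $pTR$ if its image under $F$ does. The tail of the sum is divisible by a high power of $F$, so it vanishes in $\cD$. Hence $VL\subseteq M$, and $VM\subseteq M$ follows from $VF=p$.

Next we claim that
\begin{equation}\label{eq:split}
M[p]=L[p]\oplus F(M[p]).
\end{equation}
If an element of $L[p]$ equals $F\mu$ with $p\mu=0$, then it is killed by $V$, so it is zero by Lemma~\ref{lem:yw}(3). Thus the sum is direct. We have $M=L+FM$ and $pL=FVL\subseteq FM$, so $L/pL$ surjects onto $M/FM$. Since $\sigma$ is bijective, we get
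\[ \len L[p]=\len L/pL\geq\len M/FM=\len M[F]. \]
On the other hand, $M[F]\subseteq M[p]$, so $F(M[p])$ has length $\len M[p]-\len M[F]$. This proves \eqref{eq:split}.

Set $\cM=k+y(M[p])$. By Lemma~\ref{lem:yw}, we have
\[ y(F(M[p]))\subseteq\partial_0(\cM)\qquad\text{and}\qquad y(L[p])\subseteq k+\partial_1(\cM\cap\Fil^1). \]
As $k=\partial_0(k)$, it follows from \eqref{eq:split} that $\cM$ has weight at most $1$.

It remains to find the required elements. By \eqref{eq:taylor}, the class of $\ell_a$ in $\cD$ depends only on $\ol\gamma$, so for this computation we may assume that $\gamma\in(T^iR)^g$. The coefficient of $T^n$ in $\ell_a$ then involves only monomials $x^\alpha$ with $|\alpha|\leq n/i$, so its valuation is at least $-\log_p(n/i)$. Hence $\nu(\ell_a)\geq i$ and $\nu(F^{b+1}\ell_a)\geq N$. It follows that $F^b\ell_a\in M[F]\subseteq M[p]$. Because the coordinates are exponential, $\ell_a$ agrees with $\gamma_a$ in degrees less than $pi$. So $F^b\ell_a$ agrees with $\Phi^b(\gamma_a)$ in degrees less than $ip^{b+1}$, and in particular in degrees less than $N$. Therefore $y(F^b\ell_a)$ is the class of $\ol\gamma_a^{\,p^b}$.
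\end{proof}

\section{Contact criterion}\label{sec:contact}

\subsection{Contact order}

For $\xi\in\Lie G_k$, let $D_\xi$ be the corresponding translation-invariant derivation on $G_k$. For $x\in G(k)$ and $s\leq p$, the formula
\[ f\longmapsto\sum_{j<s}\frac{(D_\xi^jf)(x)}{j!}\,t^j \]
defines a ring homomorphism $\cO_{G_k,x}\to k[t]/(t^s)$. We call the resulting point of $G_k$ the \emph{jet $x+\exp(t\xi)$ of length $s$}. If $\xi\neq0$, it is a closed immersion of $\Spec k[t]/(t^s)$.

\begin{definition}\label{def:contact}
Let $Y\subseteq G_k$ be a closed subscheme and $x\in Y(k)$. The \emph{contact order} $c(Y,x)$ is the largest $s\leq p$ such that $Y$ contains a jet $x+\exp(t\xi)$ of length $s$ with $\xi\neq0$.
\end{definition}

Thus, if $c=c(Y,x)<p$, then for each $\xi\neq0$ there are a local equation $f$ of $Y$ and an integer $j\leq c$ with $(D_\xi^jf)(x)\neq0$.

\begin{remark}\label{rem:coordinates}
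In exponential coordinates at the origin, $d\lambda_a\equiv dx_a$ modulo forms with coefficients in $(x)^{p-1}$. So $D_\xi\equiv\sum\xi_a\,\partial/\partial x_a$ modulo vector fields with coefficients in $(x)^{p-1}$. If $f=\sum_jf_j\in k[[x]]$ with $f_j$ homogeneous of degree $j$, it follows that $(D_\xi^jf)(0)=j!\,f_j(\xi)$ for $j<p$. In other words, the jet $\exp(t\xi)$ is given by $x_a=t\xi_a$.
\end{remark}

\subsection{Theorem A}

We prove a slightly stronger statement, in which the bound improves as $Q$ moves away from the unramified points.

\begin{theorem}\label{thm-A}
Let $X\subseteq G$ be a closed subscheme, and let $Q$ be a ramified division point whose reduction $x$ lies on $X_k$. Assume that $c=c(X_k,x)\leq p-2$. Let $Q_0\in G(W)$ be any lift of $x$, and put $\rho=v(Q,Q_0)$. Then
\[ v(Q,X)\leq\frac{c}{p-1}\,\min(1,\,p\rho). \]
\end{theorem}

\begin{proof}
A lift $Q_0$ exists because $G$ is smooth. After translating $X$ and $Q$, we may assume that $Q_0=0$. Then $Q$ is a point of the formal group of $G$, for which we choose exponential coordinates $x_1,\dots,x_g$. If $nQ\in G(W)$, then $\lambda(Q)=\lambda(nQ)/n\in K^g$.

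Let $E=K(Q)$, which has degree $N\geq2$, and use Notation~\ref{not:E}. Choose $\gamma\in(TR)^g$ with $x_a(Q)=\gamma_a(\pi)$, and let $i=\min_a\ord\ol\gamma_a$. Suppose that $i\geq N$. Then the Galois conjugates of $Q$ have coordinates divisible by $p$, and they all have the same logarithm. As $p$ is odd, $\lambda$ is injective on such points, so $Q$ is unramified, a contradiction. Hence $i<N$, and $\rho=i/N$.

Let $b$ and $\cM$ be as in Proposition~\ref{prop:weight}, and put $s=ip^b$. The space $\cM$ contains an element of order $s<N$. By Lemma~\ref{lem:gap} and the definition of $b$,
\begin{equation}\label{eq:s}
\frac Np\leq s\leq\frac N{p-1}.
\end{equation}

Let $\xi\in k^g$ be the coefficient of $T^i$ in $\ol\gamma$, so $\xi\neq0$. By Remark~\ref{rem:coordinates}, there is a local equation $f$ of $X$ whose reduction $\ol f=\sum_{j\geq1}f_j$ satisfies $f_{j_0}(\xi)\neq0$ for some $j_0\leq c$. Let $z_j\in\ol O$ be the class of $f_j(\ol\gamma)^{p^b}$. This is a form of degree $j$ in the classes of the $\ol\gamma_a^{\,p^b}$. So $z_j\in\cM^j$, and
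\begin{equation}\label{eq:lower}
\ord z_j\geq js\geq jN/p\qquad\text{for all }j.
\end{equation}
The series $f_{j_0}(\ol\gamma)^{p^b}$ has order exactly $j_0s$, which is at most $(p-2)N/(p-1)<N$ by \eqref{eq:s}. Hence $z_{j_0}\neq0$.

Let $j\leq j_0$ be the least index with $z_j\neq0$. By Lemmas~\ref{lem:products} and~\ref{lem:gap}, and since $j<p-1$,
\[ \ord z_j\leq\frac{jN}{p-1}<\frac{(j+1)N}{p}. \]
By \eqref{eq:lower}, every later term has larger order than $z_j$. Therefore $\ol f(\ol\gamma)^{p^b}$, whose class in $\ol O$ is $\sum_l z_l$, has order at most $cN/(p-1)<N$. We conclude that
\[ v(Q,X)\leq v(f(Q))=\frac{\ord\ol f(\ol\gamma)}{N}\leq\frac{c}{p^b(p-1)}. \]
Finally, $p^{-b}\leq1$, and $p^{-b}\leq pi/N=p\rho$.
\end{proof}

\begin{example}\label{ex:sharp}
Let $G=\mathbb G_m$ with coordinate $z$, and let $Q$ be a primitive $p$th root of unity. For $c\leq p-2$, the subscheme $X$ defined by $(z-1)^c$ has contact order $c$, and $v(Q,X)=c/(p-1)$. The subscheme defined by $1+z+\dots+z^{p-1}$ has contact order $p-1$, and it contains $Q$. So both the bound and the hypothesis in Theorem~A are sharp.

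For a smooth example, take the curve $z_1+z_2=1$ in $\mathbb G_m^2$. The equations $\xi_1z_1+\xi_2z_2=\xi_1^2z_1+\xi_2^2z_2=0$ have no solution with $\xi\neq0$ on this curve, so its contact order is $2$ everywhere. Its division points are therefore unramified for $p\geq5$. For $p=3$ it contains the ramified point $(\zeta_6,\zeta_6^{-1})$.
\end{example}

\begin{example}
Let $p\geq5$, and let $X$ be a smooth proper curve of genus at least $2$ over $W$, embedded in its Jacobian. We claim that $c(X_k,x)\leq3$ for all $x$. Otherwise $X_k$ contains a jet of length $4$, and $t$ lifts to a local parameter at $x$. The regular differentials on $X_k$ are restrictions of invariant differentials, so by Remark~\ref{rem:coordinates} each is a constant multiple of $dt$ modulo $t^3$. None of them vanishes at $x$ to order exactly $1$ or $2$. By Riemann--Roch, $2$ and $3$ are then not Weierstrass gaps at $x$. So there is at most one gap, which contradicts the assumption on the genus.

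Thus every ramified division point satisfies $v(Q,X)\leq3/(p-1)$. In particular, we recover Coleman's conjecture. That statement is due to Minamide \cite{Min}, who needs good reduction only for the Jacobian.
\end{example}

\section{Subvarieties of abelian varieties}\label{sec:abelian}

In this section we bound the contact order on an abelian variety $A$ of dimension $g$ over $k$. For a point $z$, we write $\tau_z$ for translation by $z$.

\subsection{Theorem B}

We first record the form of B\'ezout's inequality that we need.

\begin{lemma}\label{lem:bezout}
Let $\cH$ be an ample line bundle on $A$, and let $J$ be an ideal sheaf such that $J\otimes\cH$ is globally generated. Let $B\neq A$ be an irreducible component of $V(J)$, and let $S$ be the local ring of $A$ at the generic point of $B$. Then $\len S/JS\leq(\cH^g)$.
\end{lemma}

\begin{proof}
Let $r$ be the codimension of $B$. Starting from $Z_0=A$, we construct effective cycles $Z_a$ of codimension $a\leq r$, all of whose components contain $B$. For $a<r$, no component of $Z_a$ lies in $V(J)$, since $B$ is a component of $V(J)$. Choose a section $s_{a+1}$ of $J\otimes\cH$ that vanishes identically on none of them. Intersect $Z_a$ with its divisor, and discard the components that do not contain $B$, to get $Z_{a+1}$.

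The degree with respect to $\cH$ does not increase in this process. The sections $s_1,\dots,s_r$ give a regular sequence in the regular local ring $S$, so $Z_r$ is $B$ with multiplicity $\len S/(s_1,\dots,s_r)$. This multiplicity is at least $\len S/JS$, and $B$ has degree at least $1$.
\end{proof}

\begin{proposition}\label{prop:zero}
Let $\cL$ be an ample, globally generated line bundle on $A$. Let $Y\subseteq A$ be a closed subscheme of dimension at most $n$, with ideal sheaf $I$, such that $I\otimes\cL$ is globally generated. Put $d=2^g(\cL^g)$, and assume that $(n+1)d<p$. If $c(Y,x)>(n+1)d$, then $x+B\subseteq Y$ for some nonzero abelian subvariety $B$.
\end{proposition}

\begin{proof}
Choose $\xi\neq0$ such that $Y$ contains the jet $x+\exp(t\xi)$ of length $(n+1)d+1$, and put $D=D_\xi$. Let $I_j$ be the ideal sheaf generated by the $D^af$, for $a\leq j$ and $f$ a local section of $I$, and let $Y_j=V(I_j)$. Then $D(I_j)\subseteq I_{j+1}$, and $x\in Y_j$ for $j\leq(n+1)d$.

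We claim that $\tau_z^*I_j\otimes\cL^2$ is globally generated for all $z\in A(k)$ and $j<p$. Let $\varepsilon$ be the jet $z+\exp(t\xi)$ of length $j+1$. By the theorem of the square, $\tau_\varepsilon^*\cL\otimes\tau_{-\varepsilon}^*\cL\cong\cL^2$ on $A\times\Spec k[t]/(t^{j+1})$. For $f\in H^0(I\otimes\cL)$ and $s\in H^0(\cL)$, we can therefore write
\[ \tau_\varepsilon^*f\cdot\tau_{-\varepsilon}^*s=\sum_{a\leq j}g_at^a\qquad\text{with }g_a\in H^0(A,\cL^2). \]
Locally, the left side is a multiple of $\sum_{a\leq j}\tau_z^*(D^af)\,t^a/a!$, where $f$ is regarded as a function through a trivialization of $\cL$. The multiplier is a unit wherever $\tau_{-z}^*s$ does not vanish. Hence the $g_a$ are sections of $\tau_z^*I_j\otimes\cL^2$, and near such a point they generate the same ideal as the $\tau_z^*(D^af)$ with $a\leq j$. Varying $f$ and $s$, and using the Leibniz rule, proves the claim.

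The $n+2$ integers $\dim_xY_0\geq\dim_xY_d\geq\dots\geq\dim_xY_{(n+1)d}$ lie between $0$ and $n$. So $\dim_xY_j=\dim_xY_{j+d}$ for some $j\leq nd$. Choose an irreducible component $Z$ of $Y_{j+d}$ through $x$ of this dimension, with its reduced structure. It is also a component of $Y_j$. Let $B$ be the reduced identity component of the stabilizer of $Z$. Then $x+B\subseteq Z\subseteq Y$, so it suffices to show that $\xi\in\Lie B$.

Set $J=\sum_{z\in Z(k)}\tau_z^*I_j$. By the claim, $J\otimes\cL^2$ is globally generated. The points of $V(J)$ are the points $a$ with $Z+a\subseteq Y_j$, so $B\subseteq V(J)$. If $B'$ is an irreducible closed set with $B\subseteq B'\subseteq V(J)$, then $Z+B'$ is irreducible and lies between $Z$ and $Y_j$. Hence $Z+B'=Z$ and $B'=B$. Thus $B$ is a component of $V(J)$.

Suppose that $\xi\notin\Lie B$, and let $(S,\mathfrak q)$ be the local ring of $A$ at the generic point of $B$. There is then $u\in\mathfrak q$ such that $Du$ is a unit. For $0\leq a\leq d$, consider the ideals
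\[ \mathfrak q_a=\{f\in S \mid f,Df,\dots,D^af\in\mathfrak q\}. \]
Since $Z+B\subseteq Y_{j+d}$, we have $JS\subseteq\mathfrak q_d$. For $1\leq a\leq d$, we have $D^a(u^a)\equiv a!\,(Du)^a$ modulo $\mathfrak q$, and $a<p$. So $u^a\in\mathfrak q_{a-1}\smallsetminus\mathfrak q_a$. It follows that $\len S/JS\geq d+1$. This contradicts Lemma~\ref{lem:bezout} for $\cH=\cL^2$, since $(\cH^g)=d$.
\end{proof}

\begin{theorem}\label{thm-B}
Let $\cA$ be an abelian scheme of relative dimension $g$ over $W$, and let $X\subseteq\cA$ be a closed subscheme. Suppose that $X_k$ has dimension $n$ and is cut out, as a scheme, by sections of an ample, globally generated line bundle $\cL$ on $\cA_k$. Put $c_0=(n+1)2^g(\cL^g)$, and assume that $p\geq c_0+2$.

Let $Q$ be a ramified division point with $v(Q,X)>c_0/(p-1)$, for example one that lies on $X$. Then $X_k$ contains a translate of a nonzero abelian subvariety passing through the reduction of $Q$.
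\end{theorem}

\begin{proof}
The reduction $x$ of $Q$ lies on $X_k$, because $v(Q,X)>0$. If $c(X_k,x)\leq c_0$, then Theorem~\ref{thm-A} gives $v(Q,X)\leq c_0/(p-1)$, contrary to assumption. So $c(X_k,x)>c_0$, and Proposition~\ref{prop:zero} applies.
\end{proof}

\begin{remark}
Let $X$ be a subvariety of an abelian variety over a number field. Let $\mathfrak p$ be an absolutely unramified prime at which the abelian variety has good reduction. The completed maximal unramified extension of the local ring at $\mathfrak p$ is $W(\ol{\mathbb F}_p)$, and we may apply Theorem~\ref{thm-B} to the Zariski closure of $X$ over this ring. Suppose that the special fiber satisfies the numerical hypothesis and contains no translate of a nonzero abelian subvariety. Then the points of $X$ in the divisible hull of the Mordell--Weil group generate an extension that is unramified at $\mathfrak p$.
\end{remark}

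\subsection{Theorem C}

\begin{theorem}\label{thm-C}
Let $\cA$ be an abelian scheme of relative dimension $g$ over $W$, and let $\cH$ be a very ample line bundle on $\cA_k$. Let $1\leq r\leq g$, put $c=\lfloor(2g-1)/r\rfloor$, and let $e_1,\dots,e_r\geq c$. Assume that $p\geq c+2$.

Then there is a dense open subset $U$ of $\prod_aH^0(\cA_k,\cH^{e_a})$ with the following property. If $X\subseteq\cA$ is a closed subscheme and $X_k$ is defined by a tuple in $U$, then $v(Q,X)\leq c/(p-1)$ for every ramified division point $Q$. In particular, all division points on $X$ are unramified.
\end{theorem}

\begin{proof}
Consider the jets $x+\exp(t\xi)$ of length $c+1$ with $\xi\neq0$. Scaling $\xi$ does not change the corresponding closed subscheme of $\cA_k$. So these subschemes are parametrized by $\cA_k\times\mathbb P(\Lie\cA_k)$, which has dimension $2g-1$.

A subscheme of length $c+1$ in a projective space imposes independent conditions on forms of any degree at least $c$. Hence the tuples vanishing on a given jet form a linear subspace of codimension $r(c+1)$. Since $r(c+1)>2g-1$, the union of these subspaces is not dense. Let $U$ be the complement of its closure. For a tuple in $U$, the contact order of $X_k$ is at most $c\leq p-2$ at every point, and Theorem~\ref{thm-A} applies.
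\end{proof}

We always have $c\leq2g-1$, and $c\leq3$ when $r\geq g/2$. This gives the two cases of Theorem~C.

\end{document}
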